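\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\Id}{\mathbf I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\eps}{\varepsilon}

\title{Clustering is statistically as easy as classification\\ in every Gaussian Mixture Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare clustering with supervised classification for a mixture of $K$ Gaussian distributions. We show that \emph{any} classification rule trained on $(1-\eps)n$ labelled observations can be turned into a clustering procedure for $n$ unlabelled observations such that
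$$
\text{clustering risk}\ \le\ C\times\text{classification risk}+Ce^{-cn^{1/3}}.
$$
The inequality holds at every mixture, in every dimension, with no assumption on the means or the covariances. The constants depend only on $K$, $\eps$ and a lower bound on the weights. A converse holds as well, and $(1-\eps)n$ cannot be replaced by any $n-o(n)$. The proof rests on a dimension-free large deviation inequality for sampling a set by a random sphere. The procedure is not computationally efficient.

As an application, we find the sharp threshold for exact recovery when the covariances are unknown, unequal and arbitrarily ill-conditioned, in any dimension $p=o(n)$. For equal weights, the critical Chernoff information between components is
$$
\bar I_n=\frac12\left(1+\sqrt{1+\frac{Kp^2}{2n\log n}}\right)\log n .
$$
\end{abstract}

\section{Introduction}

How much is lost when the labels of a sample are removed? For two symmetric Gaussian components with isotropic noise, Ndaoud \cite{ndaoud} found the sharp threshold for exact recovery and showed that it agrees with that of a supervised oracle. He raised the problem of extending this theory to several communities and to general covariances. We show that the agreement between the supervised and unsupervised problems holds for all Gaussian mixtures, and we use it to compute the threshold in the general model.

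\subsection{The general Gaussian Mixture Model}

Let $(Y_1,\eta_1),\dots,(Y_n,\eta_n)$ be i.i.d.\ in $\R^p\times[K]$, where $[K]=\{1,\dots,K\}$ and $K\ge2$. Their common law $P$ is given by
\begin{equation}\label{model}
\PP(\eta_i=k)=w_k,\qquad Y_i\mid\{\eta_i=k\}\ \sim\ P_k=\cN(\theta_k,\Sigma_k).
\end{equation}
Let $\mathcal G_\alpha$ be the set of all such laws with $\min_kw_k\ge\alpha>0$. The matrices $\Sigma_k$ are arbitrary and may be singular. For $x,z\in[K]^n$, set
$$
H(x,z)=\#\{i:x_i\ne z_i\},\qquad r(x,z)=\min_\pi H(\pi\circ x,z),
$$
where $\pi$ ranges over the permutations of $[K]$. A \emph{clustering procedure} $\hat\eta\in[K]^n$ is a measurable function of $Y_1,\dots,Y_n$. Its risk is
$$
\cC(\hat\eta,P)=\frac1n\,\E\,r(\hat\eta,\eta).
$$
A \emph{classification rule of sample size $m$} is a measurable map $g$ that takes $m$ labelled points and a new point, and returns an element of $[K]$. Its risk is
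$$
\cS(g,P)=\PP\big(g\big((Y_i,\eta_i)_{i\le m};Y_{m+1}\big)\ne\eta_{m+1}\big).
$$
Both kinds of procedures may use independent randomization.

\medskip\noindent{\bf Notation.} We write $\gamma$ for the standard Gaussian measure and $\Id$ for the identity matrix. The Euclidean, operator and Frobenius norms are $\|\cdot\|$, $\|\cdot\|_{op}$ and $\|\cdot\|_F$, and $\|\cdot\|_2$ is the $L^2$ norm under a standard Gaussian measure. The Kullback--Leibler divergence is $\KL$, and $\TV(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$. All sets are Borel, medians are lower medians, and ties are broken lexicographically. The positive constants $c,C$ may change between occurrences. They never depend on $n$, $p$, $g$ or the components $P_k$. Proofs are given in the Appendix.

\subsection{Related literature}

\subsubsection{Clustering versus classification}

For isotropic noise, Lu and Zhou \cite{luzhou} obtained the optimal error exponent in moderate dimension. Giraud and Verzelen \cite{gv} identified the signal-to-noise ratio in high dimension, and supported it by a comparison with the supervised problem. The sharp threshold is due to \cite{ndaoud} for two components and to \cite{chenyang} for slowly growing $K$. Even, Giraud and Verzelen \cite{egv} treat large $K$ up to constants. The value of labels was also studied in regular parametric models \cite{castelli}, and at constant signal-to-noise ratio \cite{lelarge}, where labels do improve the limiting error.

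These comparisons are made by computing the risks in a specific model. They leave two questions open.
\begin{itemize}
\item Is there a general reduction from clustering to classification, valid even when neither risk can be computed?
\item Does it hold under arbitrary structural assumptions or priors on the parameters, and in any dimension?
\end{itemize}

\subsubsection{Mixtures with unknown covariances}

Chen and Zhang \cite{chenzhang} give optimal exponents for well-conditioned covariances when the dimension is fixed or grows slowly. Davis, D\'iaz and Wang \cite{ddw} allow an arbitrary common covariance, and obtain the sharp threshold for two components when $p\log n=o(n)$. Dreveton et al.\ \cite{dreveton} prove lower bounds in terms of the Chernoff information, which governs the error when the parameters are known. Minsker, Ndaoud and Shen \cite{minsker} study the supervised anisotropic problem. Huang and Gu \cite{huanggu} obtain optimal rates for high-dimensional anisotropic mixtures whose signal is carried by the centers.

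When components may differ through their covariances alone, about $p^2/2$ parameters per component are relevant. To our knowledge, the following questions have not been answered.
\begin{itemize}
\item What is the sharp threshold for exact recovery with arbitrary unknown covariances?
\item At which dimension does the cost of not knowing them appear?
\end{itemize}

\subsection{Main contribution}

Our main result, Theorem~\ref{thm:main}, converts any classification rule into a clustering procedure. The price is a factor $1/(1-\eps)$ in the sample size, a constant factor in the risk, and a superpolynomially small remainder. The rule is used as a black box, and the bound holds at each mixture separately. Therefore any minimax, Bayesian or adaptive guarantee for classifying Gaussian data is also a guarantee for clustering them. Propositions~\ref{prop:converse} and~\ref{prop:eps} give the converse and show that the loss in sample size is necessary.

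The idea is to train the rule on every possible labelling and to check which of the resulting classifiers separate two \emph{Gaussian} populations. This requires estimating the measure of an arbitrary set under an unknown Gaussian law, in a dimension that may far exceed the sample size. Moreover, the estimate must survive a union bound over $K^n$ labellings. Theorem~\ref{thm:sampling} provides such an estimate.

We then solve the supervised problem for arbitrary covariances and transfer the solution. For $p=o(n)$, equal weights and pairwise Chernoff information at least $I$, the minimax clustering risk is
$$
\exp\left(-(1+o(1))\,\frac{I^2}{I+Kp^2/(8n)}\right)
$$
whenever the exponent diverges and is $o(n^{1/3})$; see Theorem~\ref{thm:exponent}. This gives the threshold $\bar I_n$ and a critical dimension $\sqrt{n\log n}$.

\section{Non-asymptotic equivalence of clustering and classification}

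\begin{theorem}\label{thm:main}
Let $K\ge2$, $\alpha>0$ and $\eps\in(0,1)$. There are $c,C>0$, depending only on $(K,\alpha,\eps)$, with the following property. For all $n$ and $p$, and every classification rule $g$ of sample size $m\le(1-\eps)n$, there is a clustering procedure $\hat\eta$ such that
$$
\cC(\hat\eta,P)\le C\,\cS(g,P)+Ce^{-cn^{1/3}}\qquad\text{for all }P\in\mathcal G_\alpha .
$$
\end{theorem}

The procedure depends only on $g$, $K$, $\alpha$ and $\eps$. It is described in Section~\ref{sec:procedure}. The opposite direction is elementary, and its idea underlies the usual lower bounds for clustering, including that of \cite{ndaoud}.

\begin{proposition}\label{prop:converse}
For every clustering procedure $\hat\eta$, there is a classification rule $g$ of sample size $n-1$ such that $\cS(g,P)\le C\,\cC(\hat\eta,P)+Ce^{-cn}$ for all $P\in\mathcal G_\alpha$. Here $c,C$ depend only on $(K,\alpha)$.
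\end{proposition}

Taking suprema, or integrating against a prior, gives the following.

\begin{corollary}\label{cor}
For an arbitrary $\Omega\subseteq\mathcal G_\alpha$, let $\cC_n^*=\inf_{\hat\eta}\sup_{P\in\Omega}\cC(\hat\eta,P)$. Let $\cS^*_m$ be the corresponding minimax risk of classification with sample size $m$. Then
$$
c\,\cS^*_{n-1}-e^{-cn}\ \le\ \cC^*_n\ \le\ C\,\cS^*_{\lfloor(1-\eps)n\rfloor}+Ce^{-cn^{1/3}} .
$$
The same inequalities hold for the Bayes risks under any prior on $\mathcal G_\alpha$.
\end{corollary}

Theorem~\ref{thm:main} fails for general distributions. For instance, take uniform points in a square, labelled either by left and right halves or by top and bottom halves. Classification is then easy and clustering is impossible. The condition on $m$ cannot be weakened either.

\begin{proposition}\label{prop:eps}
Let $K=2$ and $m/n\to1$. There are dimensions $p<n$ and sets $\Omega\subseteq\mathcal G_{1/2}$ such that $\cS^*_m\to0$ while $\cC^*_n\to1/2$.
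\end{proposition}

\section{Estimating the measure of a set}

Let $y_1,\dots,y_t$ be i.i.d.\ from a Gaussian law $P_0$, with $t\ge2$. Let $u$ be uniform on the sphere
$$
\mathbb S_t=\Big\{u\in\R^t:\ \sum_ju_j=1,\ \sum_ju_j^2=1\Big\}.
$$
For fixed $u\in\mathbb S_t$, the vector $\sum_ju_jy_j$ again has law $P_0$. Hence
\begin{equation}\label{def:Q}
Q(A)=\PP_u\Big(\sum_{j=1}^tu_jy_j\in A\Big)
\end{equation}
is an unbiased estimator of $P_0(A)$. This is the classical Rao--Blackwell estimator, cf.\ \cite{ghurye}. When $P_0$ is nondegenerate and $p\ge t$, the measure $Q$ is singular with respect to $P_0$. It is nevertheless accurate on each fixed set.

\begin{theorem}\label{thm:sampling}
The following statements hold for every $p$, every Gaussian law $P_0$ on $\R^p$ and every $A\subseteq\R^p$.
\begin{itemize}
\item[(i)] There is an absolute constant $c_0>0$ such that, with probability at least $0.9$,
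$$
\tfrac12P_0(A)-e^{-c_0\sqrt t}\le Q(A)\le25P_0(A).
$$
\item[(ii)] For every $L>0$ there are $q_0,q_1,t_0>0$, depending only on $L$, such that for $t\ge t_0$,
\begin{align}
P_0(A)\ge1/2\quad&\Longrightarrow\quad\PP(Q(A)\le q_0)\le e^{-Lt},\label{lower}\\
P_0(A)\le q_1\quad&\Longrightarrow\quad\PP(Q(A)>q_0)\le e^{-Lt}.\label{upper}
\end{align}
\end{itemize}
\end{theorem}

The main point is that $L$ in \eqref{lower} is arbitrary. The empirical frequency lacks this property, since it misses a set of measure $1/2$ with probability $2^{-t}$.

Sampling a set by a random subspace was studied by Raz \cite{raz}, Klartag and Regev \cite{kr} and Grupel \cite{grupel}. The use of hypercontractivity in (i) follows the idea of \cite{kr}, and the averaging over circles in Lemma~\ref{lem:stable} is related to \cite{grupel}. We are not aware of an earlier dimension-free bound with arbitrary rate as in \eqref{lower}.

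To prove \eqref{lower}, we condition on the bad event and then on some of the observations, as in the pinning argument of \cite{montanari,rt}. This produces a law that is almost invariant under normalized sums. We show that such a law charges every set of large Gaussian measure. This step can be viewed as a dimension-free stability result for P\'olya's characterization of the normal law \cite{polya}.

\section{From a classification rule to a clustering procedure}\label{sec:procedure}

We define the first two steps for $m\le(1-\eps/2)n$, so that they can also be run on $n-1$ points. Throughout, $n$ exceeds a constant depending on $(K,\alpha,\eps)$.

Split $[n]$ into $J=\lceil5/\eps\rceil$ folds $F_1,\dots,F_J$ whose sizes differ by at most one. For $a\ne b$, fix a set $T_{ab}=T_{ba}$ of $m$ indices outside $F_a\cup F_b$. Each labelling $x\in[K]^n$ defines the classifiers
$$
g^x_{ab}=g\big((Y_i,x_i)_{i\in T_{ab}};\,\cdot\,\big).
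$$
For $S\subseteq[n]$, let $Q_S$ be the statistic \eqref{def:Q} computed from $(Y_i)_{i\in S}$. Let $\delta_0\le\alpha/20$ be a small constant depending on $(K,\alpha,\eps)$, chosen in the proof. Set $t=\lfloor\delta_0n/(K^2J)\rfloor$, and take $q_0,q_1$ from Theorem~\ref{thm:sampling} with $L=2K^2J\log(8K)/\delta_0$.

\medskip\noindent{\bf Step 1: initialization.} Call two sets $S,S'$ of size $t$ \emph{separated} if there are $a\ne b$, $z\in[K]^n$ and $k\in[K]$ such that
$$
S\cup S'\subseteq F_a\cup F_b,\qquad Q_S(g^z_{ab}\ne k)\le q_0,\qquad Q_{S'}(g^z_{ab}=k)\le q_0 .
$$
Let $x^0$ be a labelling none of whose classes contains two separated sets. If there is none, choose $x^0$ arbitrarily.

\medskip\noindent{\bf Step 2: refinement.} Put $\delta_j=2^{-j}\delta_0$ and $\tau_j=\exp(-c_0\delta_j^{-1/3})$. Given a labelling $x$, cut each set $\{i\in F_b:x_i=k\}$ into consecutive blocks of length $\lceil\delta_j^{-2/3}\rceil$, discarding the remainder. Define
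$$
V_j(x)=\max_{a\ne b}\ \max_k\ \operatorname*{median}_S\,Q_S(g^x_{ab}\ne k),
$$
where $S$ ranges over the blocks associated with $(b,k)$. An empty median equals $1$. Define a new labelling by $\Lambda(x)_i=g^x_{a,a+1}(Y_i)$ for $i\in F_a$, with fold indices taken modulo $J$. For $j=0,1,\dots$, do the following.
\begin{itemize}
\item Let $z^j$ minimize $V_j$ over $\{z:r(z,x^j)\le\delta_jn\}$.
\item If $V_j(z^j)>\tau_j$ or $\delta_j\le1/n$, stop and return $\hat z=z^j$ and $\hat h=g^{z^j}_{12}$.
\item Otherwise set $x^{j+1}=\Lambda(z^j)$.
\end{itemize}
Each round shrinks the set of candidate labellings. This permits longer blocks, which can certify smaller error probabilities.

\medskip\noindent{\bf Step 3: labelling.} Run Steps 1--2 on the whole sample to get $\hat z^{(0)}$. For each $i$, run them without $Y_i$ to get $(\hat z^{(i)},\hat h^{(i)})$. Let $\sigma_i$ be the permutation minimizing the Hamming distance between $\sigma_i\circ\hat z^{(i)}$ and $\hat z^{(0)}$ on $[n]\setminus\{i\}$. Output
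$$
\hat\eta_i=\sigma_i\big(\hat h^{(i)}(Y_i)\big).
$$
This leave-one-out alignment is taken from Gao, Ma, Zhang and Zhou \cite{gao}. The median over blocks is the usual median-of-means device.

To state the guarantee for Steps 1--2, let
$$
\err(x,\pi)=\max_{a\ne b}\max_kP_{\pi(k)}(g^x_{ab}\ne k),\qquad \err^*=\err(\eta,\mathrm{id}).
$$
Bounding the maxima by sums gives $\E\,\err^*\le J^2\cS(g,P)/\alpha$.

\begin{proposition}\label{prop:learn}
Let $P\in\mathcal G_\alpha$. Outside an event of probability at most $C\cS(g,P)+Ce^{-cn^{1/3}}$, each true class has at least $\alpha n/2$ points, and there is a permutation $\pi$ such that
$$
H(\pi\circ\hat z,\eta)\le2\delta_0n,\qquad\max_kP_{\pi(k)}(\hat h\ne k)\le100\,\err^*+4e^{-c_0n^{1/3}}.
$$
\end{proposition}

\section{Asymptotic analysis. Phase transition for arbitrary covariances}\label{sec:sharp}

In this section $n\to\infty$, while $K$ and the weights $0<w_1\le\dots\le w_K$ are fixed. We identify a nondegenerate Gaussian law with its density. The Chernoff information between two components is
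$$
\mathrm{Ch}(P_k,P_l)=\max_{0\le s\le1}\Big(-\log\int P_k^{1-s}P_l^s\Big).
$$
Let $\Omega_I$ be the set of mixtures \eqref{model} with these weights, invertible covariances, and $\mathrm{Ch}(P_k,P_l)\ge I$ for all $k\ne l$. Define
$$
\Psi_I=\inf_{\hat\eta}\sup_{P\in\Omega_I}\cC(\hat\eta,P),\qquad
v_n=\frac{p^2}{16n}\Big(\frac1{w_1}+\frac1{w_2}\Big),\qquad R_n=\frac{I^2}{I+v_n}.
$$
Both $p$ and $I$ may depend on $n$.

\begin{theorem}\label{thm:exponent}
If $p=o(n)$, $R_n\to\infty$ and $R_n=o(n^{1/3})$, then $\Psi_I=\exp(-(1+o(1))R_n)$.
\end{theorem}

By Corollary~\ref{cor}, it suffices to study classification. The rule we use compares classes $k$ and $l$ through the quadratic score
\begin{equation}\label{def:f}
f(y)=\tfrac12(y-\hat\theta_k)^\top\hat\Theta_k(y-\hat\theta_k)-\tfrac12(y-\hat\theta_l)^\top\hat\Theta_l(y-\hat\theta_l).
\end{equation}
Here $\hat\theta_k$ is the mean of $N_k$ training points of class $k$. The matrix $\hat\Theta_k$ is $N_k-p-2$ times the inverse of their centered scatter matrix, so it is unbiased for $\Sigma_k^{-1}$. The cutoff for $f$ is calibrated on held-out points using Theorem~\ref{thm:sampling}(i). The rule does not need to know $I$.

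We use the same notions of recovery as \cite{ndaoud}.

\begin{definition}
Almost full recovery is possible if $\Psi_I\to0$. Exact recovery is possible if $n\Psi_I\to0$, and impossible if $\liminf n\Psi_I>0$.
\end{definition}

\begin{theorem}\label{thm:threshold}
Let $p=o(n)$, fix $\eps\in(0,1)$, and set
$$
\bar I_n=\frac12\Big(1+\sqrt{1+4v_n/\log n}\Big)\log n .
$$
\begin{itemize}
\item[(i)] Almost full recovery is possible if and only if $I/(1+p/\sqrt n)\to\infty$.
\item[(ii)] Exact recovery is possible if $I\ge(1+\eps)\bar I_n$, and impossible if $I\le(1-\eps)\bar I_n$.
\end{itemize}
\end{theorem}

For equal weights we have $v_n=Kp^2/(8n)$, and there are two regimes.
\begin{itemize}
\item If $p=o(\sqrt{n\log n})$, then $\bar I_n\sim\log n$. Knowing the parameters would not lower the threshold.
\item If $\sqrt{n\log n}=o(p)$, then $\bar I_n\sim p\sqrt{K\log n/(8n)}$. In this regime the mixture itself cannot be estimated in total variation, since that requires order $p^2$ observations up to logarithms \cite{ashtiani}. Its labels can still be recovered exactly.
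\end{itemize}
For $K=2$, the threshold has the same form as that of \cite{ndaoud}. The Chernoff information replaces $\Delta^2/(2\sigma^2)$, and the parameter count $p^2/2$ replaces $p$.

\section{Discussion and open problems}

Theorem~\ref{thm:main} is information-theoretic. Our procedure enumerates labellings, and its constants are very large. A polynomial-time reduction of the same generality should not be expected. For an unknown common covariance and $p\ll n\ll p^2$, linear discriminant analysis classifies efficiently, while \cite{ddw} give evidence that clustering is computationally hard. It would be useful to identify the rules that admit an efficient reduction.

We have not determined how the constants must depend on $K$, or whether the remainder can be improved to $e^{-cn}$. The sharp threshold for arbitrary covariances when $p$ is proportional to $n$ also remains open. Corollary~\ref{cor} allows it to be studied entirely within the supervised model.

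\appendix
\section{Main proofs}

For a law $\mu$ and $\rho\in[0,1]$, let $T_\rho\mu$ be the law of $\rho X+\sqrt{1-\rho^2}\,G$, where $X\sim\mu$ and $G\sim\gamma$ are independent. On densities and on test functions, $T_\rho$ acts as the self-adjoint operator of $L^2(\gamma)$ that multiplies the Hermite component of degree $d$ by $\rho^d$. We use the following standard facts.
\begin{itemize}
\item[(F1)] \emph{Isoperimetry} \cite{ledoux}. If $\gamma(B)\ge\PP(\cN(0,1)>x)$, then $\gamma\{y:\mathrm{dist}(y,B)>x+s\}\le e^{-s^2/2}$ for $x,s\ge0$.
\item[(F2)] \emph{Hypercontractivity} \cite{nelson}. If $X,X'$ are jointly Gaussian standard vectors with cross-covariance $\rho\Id$, then $\PP(X\in A,X'\in A)\le\gamma(A)^{2/(1+|\rho|)}$. Also, the $L^1(\gamma)$ and $L^2(\gamma)$ norms of a polynomial are comparable up to a factor depending only on its degree.
\item[(F3)] \emph{Transport} \cite{talagrand}. There is a coupling of $X\sim\mu$ and $G\sim\gamma$ with $\E\|X-G\|^2\le2\KL(\mu\|\gamma)$.
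\item[(F4)] \emph{Data processing.} $\KL(\mu\|\nu)\ge\mu(A)\log(1/\nu(A))-\log2$.
\end{itemize}

\subsection{Proof of Theorem \ref{thm:main}}

We use Proposition~\ref{prop:learn}, which is proved in Section~\ref{pf:learn}. Small values of $n$ are covered by increasing $C$. If $g$ is randomized, we condition on its random seed and average the resulting bound.

Let $\mathcal E_0$ be the good event of Proposition~\ref{prop:learn} for the whole sample, and $\mathcal E_i$ the one for the sample without $i$. Let $\pi_0,\pi_i$ be the corresponding permutations. On $\mathcal E_0\cap\mathcal E_i$, the permutation $\pi_0^{-1}\pi_i$ gives Hamming distance at most $4\delta_0n$ in Step 3. Any other permutation displaces a whole true class. It therefore gives distance at least $\alpha(n-1)/2-4\delta_0n>4\delta_0n$. Hence $\sigma_i=\pi_0^{-1}\pi_i$, and $\pi_0(\hat\eta_i)=\pi_i(\hat h^{(i)}(Y_i))$. It follows that
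$$
\E\,r(\hat\eta,\eta)\le\sum_{i=1}^n\Big[\PP(\mathcal E_0^c)+\PP(\mathcal E_i^c)+\PP\big(\mathcal E_i,\ \pi_i(\hat h^{(i)}(Y_i))\ne\eta_i\big)\Big].
$$
The triple $(\mathcal E_i,\pi_i,\hat h^{(i)})$ is independent of $(Y_i,\eta_i)$. So the last probability is at most $100J^2\cS(g,P)/\alpha+4e^{-c_0(n-1)^{1/3}}$. The other two are bounded by Proposition~\ref{prop:learn}. \qed

\subsection{Proof of Proposition \ref{prop:converse}}

Insert the new point at a uniform position $i\in[n]$ among the $n-1$ training points, and run $\hat\eta$. Find the permutation $\hat\pi$ that best matches $\hat\eta$ to the training labels, and output $\hat\pi(\hat\eta_i)$.

We may assume $\alpha n\ge4$. Suppose that every class has at least $\alpha n/2$ points and that $r=r(\hat\eta,\eta)<\alpha n/8$. Let $\pi^*$ attain $r$. Any other permutation makes at least $\alpha n/2-r-1>r$ training errors, so $\hat\pi=\pi^*$. Since $i$ is independent of the ordered sample,
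$$
\cS(g,P)\le\cC(\hat\eta,P)+\PP(r\ge\alpha n/8)+Ke^{-\alpha n/8}.
$$
Markov's inequality finishes the proof. \qed

\subsection{Proof of Proposition \ref{prop:eps}}

Let $s=\max(n-m,2)=o(n)$, $d=n-2s$, $p=d+1$ and $\Delta=n/s$. Encode the labels by $\pm1$. Let $\Omega$ consist of the models
$$
Y_i=\big(\xi_i,\ \Delta\eta_i+\beta^\top\xi_i+z_i\big),\qquad\beta\in\R^d,
$$
where $(\xi_i,z_i)$ is standard Gaussian in $\R^d\times\R$.

With $n-s$ labelled points, least squares gives $\E\|\hat\beta-\beta\|^2=d/(s-1)$. Classify a new point by the sign of its last coordinate minus $\hat\beta^\top\xi$. By Chebyshev's inequality, the risk is at most $(1+d/(s-1))/\Delta^2\le2s/n\to0$.

For clustering, take the prior $\beta\sim\cN(0,b^2\Id)$, and let $\Xi$ be the $n\times d$ matrix with rows $\xi_i$. Gaussian laws maximize entropy for a given covariance. Hence the mutual information between $\eta$ and the data is at most
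$$
\tfrac12\E\log\det\big(\Id+\Delta^2(\Id+b^2\Xi\Xi^\top)^{-1}\big).
$$
As $b\to\infty$, this tends to $s\log(1+\Delta^2)=o(n)$. Choose $b$ so that the information is $o(n)$. Fix $\delta>0$. If $\eta$ were independent of the data, the event $r(\hat\eta,\eta)\le(1/2-\delta)n$ would have probability at most $2e^{-2\delta^2n}$. By (F4), its true probability is $o(1)$, uniformly in $\hat\eta$. Since $r\le n/2$ always holds, $\cC^*_n\to1/2$. \qed

\subsection{Proof of Theorem \ref{thm:sampling}}

Write $P_0$ as an affine image of $\gamma$ and replace $A$ by its preimage. Since $\sum_ju_j=1$, we may then assume $P_0=\gamma$. Also write $u=\mathbf 1/t+\sqrt{1-1/t}\,v$, where $v$ is uniform on the unit sphere of $\mathbf 1^\perp$.

\medskip\noindent\emph{Proof of (i).} By Markov's inequality, the upper bound fails with probability at most $0.04$. The lower bound is trivial unless $\gamma(A)\ge e^{-c_0\sqrt t}$. In that case let $u'$ be an independent copy of $u$, and set $\rho=u^\top u'$. By (F2),
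$$
\E Q(A)^2\le\E\,\gamma(A)^{2/(1+|\rho|)}\le\gamma(A)^2\,\E e^{2c_0\sqrt t|\rho|}.
$$
We have $\rho=1/t+(1-1/t)v^\top v'$ and $\E e^{\lambda v^\top v'}\le e^{\lambda^2/(2(t-1))}$. Thus $\sup_t\E e^{\sqrt t|\rho|}<\infty$. By Jensen's inequality, $\E e^{2c_0\sqrt t|\rho|}\le1.01$ for a small absolute $c_0$. Chebyshev's inequality now gives $\PP(Q(A)<\gamma(A)/2)\le0.04$.

\medskip\noindent\emph{Proof of \eqref{upper}.} Let $O$ be uniform among the orthogonal matrices fixing $\mathbf 1$. Each of its columns is uniform on $\mathbb S_t$, so
$$
tQ(A)=\E_O\sum_{j=1}^t\mathbf 1\Big(\sum_iO_{ij}y_i\in A\Big).
$$
For fixed $O$, the sum is binomial with parameters $t$ and $\gamma(A)$. Given any $q_0>0$, set $\lambda=(L+1)/q_0$ and $q_1=e^{-\lambda}$. Jensen's inequality gives $\E e^{\lambda tQ(A)}\le(1+q_1e^\lambda)^t=2^t$, and \eqref{upper} follows.

\medskip\noindent\emph{A centered version of \eqref{lower}.} Let $Z$ have independent columns $z_1,\dots,z_t\sim\gamma$. Let $q(Z)=\PP_v(Zv\in A)$, where now $v$ is uniform on the unit sphere of $\R^t$. We claim that for all $L,\beta>0$ there is $q_0=q_0(L,\beta)>0$ such that, for $t\ge t_0(L,\beta)$,
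\begin{equation}\label{centered}
\gamma(A)\ge\beta\quad\Longrightarrow\quad\PP(q(Z)\le q_0)\le e^{-Lt}.
\end{equation}

Take $a_1,\xi,k$ from Lemma~\ref{lem:stable} with parameters $(8L,\beta)$, and put $q_0=a_1/5$. Suppose that the event in \eqref{centered} has probability greater than $e^{-Lt}$, and let $\nu$ be the law of $Z$ conditioned on it. Then $\KL(\nu\|\gamma^{\otimes t})\le Lt$. Moreover, $\nu$ is invariant under $Z\mapsto ZO$ for every orthogonal $O$. In particular the columns are exchangeable, and $\nu(z_j\in A)=\E_\nu q(Z)\le q_0$.

Let
$$
d_j=\E_\nu\KL\big(\nu(z_j\in\cdot\mid z_1,\dots,z_{j-1})\,\big\|\,\gamma\big).
$$
By exchangeability and convexity, $d_j$ is nondecreasing. By the chain rule, $\sum_jd_j\le Lt$. Hence $d_j\le2L$ for $j\le t/2$. Put $B=\lfloor t/(2k)\rfloor$. Among $j=0,k,\dots,(B-1)k$ there is one with $d_{j+k}-d_{j+1}\le2L/B$.

For this $j$, let $\nu_\omega$ be the conditional law of $(z_{j+1},\dots,z_{j+k})$ given $\omega=(z_1,\dots,z_j)$. It is invariant under the orthogonal group of $\R^k$. So its $k$ marginals equal one symmetric law $\mu_\omega$. We have $\E\mu_\omega(A)\le q_0$ and $\E\KL(\mu_\omega\|\gamma)=d_{j+1}\le2L$. In addition,
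$$
\E\KL(\nu_\omega\|\mu_\omega^{\otimes k})=\sum_{i=1}^kd_{j+i}-kd_{j+1}\le2Lk/B .
$$
By Markov's inequality, there is an $\omega$ such that
$$
\mu_\omega(A)\le4q_0,\qquad\KL(\mu_\omega\|\gamma)\le8L,\qquad\KL(\nu_\omega\|\mu_\omega^{\otimes k})\le8Lk/B .
$$
For large $t$, Pinsker's inequality gives $\TV(\nu_\omega,\mu_\omega^{\otimes k})\le\xi$. Under $\nu_\omega$, the vector $\sum_iv_iz_{j+i}$ has law exactly $\mu_\omega$ for every unit $v\in\R^k$. Thus Lemma~\ref{lem:stable} applies and gives $\mu_\omega(A)\ge5q_0$. This contradiction proves \eqref{centered}.

\medskip\noindent\emph{Proof of \eqref{lower}.} In an orthonormal basis of $\mathbf 1^\perp$, we have $\sum_ju_jy_j=\bar y+\sqrt{1-1/t}\,Zv$. Here $\bar y\sim\cN(0,\Id/t)$, and $Z$ is an independent standard Gaussian matrix with $t-1$ columns. Let $A_x=(A-x)/\sqrt{1-1/t}$.

Since $\E\gamma(A_{\bar y})=\gamma(A)\ge1/2$, the set $D=\{x:\gamma(A_x)\ge1/4\}$ contains $\bar y$ with probability at least $1/4$. By (F1), $\bar y$ is within distance $s=2+\sqrt{2L+2}$ of some point of $D$, except with probability $e^{-(L+1)t}$. A change of measure and the Cauchy--Schwarz inequality give $\gamma(B+h)\ge\gamma(B)^2e^{-\|h\|^2}$ for any set $B$ and vector $h$. So on this event $\gamma(A_{\bar y})\ge\beta:=e^{-2s^2}/16$.

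Apply \eqref{centered} conditionally on $\bar y$, with parameters $(L+1,\beta)$. For large $t$, we obtain
$$
\PP(Q(A)\le q_0)\le e^{-(L+1)t}+e^{-(L+1)(t-1)}\le e^{-Lt}.
$$
This completes the proof. \qed

\subsection{Proof of Proposition \ref{prop:learn}}\label{pf:learn}

With probability at least $1-Ce^{-cn}$, each class has at least $\alpha n/(2J)$ points in each fold. We condition on such an $\eta$. The observations are then independent. For a fixed labelling $x$, the classifier $g^x_{ab}$ is independent of the observations in $F_a\cup F_b$.

\medskip\noindent\emph{Initialization.} Consider all $a\ne b$, $z\in[K]^n$ and $k\in[K]$, together with all sets $S\subseteq F_a\cup F_b$ of size $t$ contained in a single true class $l$. Let $A$ be $\{g^z_{ab}=k\}$ or its complement. There are at most $2KJ^2(2K)^n$ such choices, and $e^{-Lt}\le(8K)^{-n}$. By Theorem~\ref{thm:sampling}(ii), except with probability $C4^{-n}$, all of them satisfy
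\begin{equation}\label{event1}
P_l(A)\ge1/2\ \Rightarrow\ Q_S(A)>q_0,\qquad P_l(A)\le q_1\ \Rightarrow\ Q_S(A)\le q_0 .
\end{equation}

Assume \eqref{event1} and $\err^*\le q_1$. One of $A,A^c$ has $P_l$-measure at least $1/2$. So no true class contains two separated sets, and a valid $x^0$ exists.

Call the intersection of a true class and a class of $x^0$ \emph{large} if it has at least $Jt$ points. A class of $x^0$ cannot have large intersections with two true classes $k\ne l$. Otherwise we could pick $t$ points within one fold from each intersection. By \eqref{event1} with $z=\eta$, the two resulting sets would be separated.

Each true class has at least $\alpha n/2\ge KJt$ points, so it has a large intersection with some class of $x^0$. The large intersections therefore define a bijection between the two families of classes. All other intersections have fewer than $Jt$ points, which gives
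\begin{equation}\label{init}
r(x^0,\eta)\le K^2Jt\le\delta_0n .
\end{equation}

\medskip\noindent\emph{Uniform bounds at each scale.} The procedure only visits scales $\delta=\delta_j\in[1/(2n),\delta_0]$. Fix one of them, and fix $(x,\pi)$ with $H(\pi\circ x,\eta)\le2\delta n$. We show that, except with probability $C\exp(-cn\delta^{2/3})$,
\begin{gather}
\tfrac12\err(x,\pi)-\tau_j\le V_j(x)\le25\,\err(x,\pi),\label{event2}\\
\err(x,\pi)\le4\tau_j\quad\Longrightarrow\quad H(\pi\circ\Lambda(x),\eta)\le\delta n/2.\label{event3}
\end{gather}
Here $c,C$ do not depend on $\delta_0$, provided that it is small enough.

Fix $a\ne b$ and $k$, and condition on the observations in $T_{ab}$. The set $\{i\in F_b:x_i=k\}$ has at least $\alpha n/(4J)$ points, so it yields $B\ge cn\delta^{2/3}$ blocks. At most $2\delta n\le B/10$ of them contain a point from outside class $\pi(k)$. Each of the others satisfies the inequality of Theorem~\ref{thm:sampling}(i) independently, with probability at least $0.9$. By Hoeffding's inequality, more than half of all the blocks satisfy it, except with probability $e^{-cB}$. The median then satisfies it too. A union bound over $a,b,k$ proves \eqref{event2}.

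Next fix $a$, and condition on a classifier $g^x_{a,a+1}$ with $\max_kP_{\pi(k)}(g^x_{a,a+1}\ne k)\le4\tau_j$. Its number of errors on $F_a$, after applying $\pi$, is a sum of independent indicators with mean at most $4\tau_jn$. By Chernoff's bound, this number exceeds $\delta n/(2J)$ with probability at most
$$
(8eJ\tau_j/\delta)^{\delta n/(2J)}\le\exp(-cn\delta^{2/3}).
$$
A union bound over $a$ proves \eqref{event3}.

The number of pairs $(x,\pi)$ is at most $K!\,(eK/(2\delta))^{2\delta n}$. Since $\delta\log(1/\delta)=o(\delta^{2/3})$ as $\delta\to0$, we can choose $\delta_0$ so that this factor is absorbed. Summing over the $O(\log n)$ scales, \eqref{event2} and \eqref{event3} hold for all scales and all such pairs, except with probability $Ce^{-cn^{1/3}}$.

\medskip\noindent\emph{The iteration.} Assume all the events above. We prove by induction that $r(x^j,\eta)\le\delta_jn$, starting from \eqref{init}. If this holds at step $j$, then $\eta$ is feasible in the minimization. Hence $V_j(z^j)\le V_j(\eta)\le25\,\err^*$. By the triangle inequality, $H(\pi\circ z^j,\eta)\le2\delta_jn$ for some $\pi$. Then \eqref{event2} gives
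$$
\err(z^j,\pi)\le2V_j(z^j)+2\tau_j .
$$
If the procedure continues, the right side is at most $4\tau_j$, and \eqref{event3} completes the induction step. If it stops with $V_j(z^j)>\tau_j$, the right side is at most $100\,\err^*$. In the remaining case $\delta_j\le1/n$, and the right side is at most $4e^{-c_0n^{1/3}}$.

Finally, the unconditional probability that $\err^*>q_1$ is at most $J^2\cS(g,P)/(\alpha q_1)$. \qed

\subsection{Proof of Theorem \ref{thm:exponent}}

Fix $\eps\in(0,1/20)$. Write $v=v_n$ and $R=R_n$.

\medskip\noindent{\bf Upper bound.} By Theorem~\ref{thm:main}, it is enough to construct a rule of sample size $\lfloor(1-\eps)n\rfloor$ whose risk on $\Omega_I$ is at most $Ce^{-(1-8\eps)R}$ for large $n$.

Use the first $\lfloor(1-2\eps)n\rfloor$ points to compute the scores \eqref{def:f}, and hold out the rest. Except with probability $Ce^{-cn}$, every class has $N_k\ge(1-3\eps)w_kn$ training points and at least $cn$ held-out points. Condition on such labels and fix $k<l$. Then
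$$
\frac{p^2}{16}\Big(\frac1{N_k}+\frac1{N_l}\Big)\le\frac v{1-3\eps}.
$$

\emph{Existence of a good cutoff.} Let $\psi(x)=-\log\int P_k^{1-x}P_l^x$, with maximizer $s$. Put
$$
\kappa=(1-\eps)\frac I{I+v},\qquad s_1=\kappa s,\qquad s_2=\kappa(1-s).
$$
Apply Lemma~\ref{lem:mgf} to the two orderings of the classes, and use $(1+\eps)/(1-3\eps)\le1+5\eps$. Except with probability $2e^{-cn}$,
$$
\int e^{s_1(f-f_0)}dP_k\le e^{-\Gamma_1},\qquad\int e^{-s_2(f-f_0)}dP_l\le e^{-\Gamma_2},
$$
where
\begin{align*}
\Gamma_1&=(1-\eps)\psi(s_1)-4(1+5\eps)vs_1^2-1,\\
\Gamma_2&=(1-\eps)\psi(1-s_2)-4(1+5\eps)vs_2^2-1.
\end{align*}
Set $u_*=f_0+(\Gamma_2-\Gamma_1)/\kappa$. By Markov's inequality, both $P_k(f>u_*)$ and $P_l(f\le u_*)$ are at most $\exp(-(1-s)\Gamma_1-s\Gamma_2)$. By Lemma~\ref{lem:chernoff} and $4s(1-s)\le1$,
$$
(1-s)\Gamma_1+s\Gamma_2\ge(1-\eps)\kappa(2-\kappa)I-(1+5\eps)\kappa^2v-1 .
$$
Now $2\kappa I-\kappa^2(I+v)=(1-\eps^2)R$, while $\kappa I\le R$ and $\kappa^2v\le R$. So the right side is at least $(1-8\eps)R$ for large $n$. Both errors at $u_*$ are therefore at most $\varrho:=e^{-(1-8\eps)R}$.

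\emph{Choice of the cutoff.} Cut the held-out points of each class into blocks of length $\lceil n^{2/3}\rceil$. Let $U_k(u)$ be the median of $Q_S(f>u)$ over the blocks of class $k$. Let $U_l(u)$ be the median of $Q_S(f\le u)$ over the blocks of class $l$. The first function is nonincreasing and the second is nondecreasing. Define
$$
\hat u=\inf\{u:U_k(u)\le U_l(u)\}.
$$

Almost surely $f$ is a nonconstant polynomial, so it has a continuous distribution under $P_k$ and $P_l$. Choose $u_-<u_*<u_+$ with $P_k(f>u_-)=P_l(f\le u_+)=100\varrho$. For large $n$ we have $\varrho\ge e^{-c_0n^{1/3}}$. By Theorem~\ref{thm:sampling}(i) and Hoeffding's inequality, except with probability $Ce^{-cn^{1/3}}$,
$$
U_k(u_-),\,U_l(u_+)\ge49\varrho,\qquad U_k(u_*),\,U_l(u_*)\le25\varrho .
$$
Monotonicity then gives $u_-\le\hat u\le u_+$. Hence the test that prefers $l$ when $f>\hat u$, and $k$ otherwise, has both errors at most $100\varrho$.

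The rule outputs the class that wins all its pairwise tests, or class $1$ if there is none. Its risk is at most $100K\varrho+Ce^{-cn^{1/3}}\le C\varrho$.

\medskip\noindent{\bf Lower bound.} By Proposition~\ref{prop:converse}, it is enough to bound $\cS^*_{n-1}$ from below. Passing to subsequences, we may assume that either $v/I\to0$ or $v\ge cI$.

In the first case, take identity covariances and means spaced by $\sqrt{8I}$ on a line. This mixture belongs to $\Omega_I$. Even with known parameters, the risk is at least
$$
2w_1\PP\big(\cN(0,1)>\sqrt{2I}\big)=e^{-(1+o(1))R}.
$$

In the second case, $p\to\infty$. Let $I'=(1+\eps)I$. For $k=1,2$, put $d_k=\lceil w_knv/I'\rceil\ge cn$ and
$$
P_k=\cN(0,\Sigma_k),\qquad\Sigma_k=d_kW_k^{-1},
$$
where the $W_k$ are independent standard Wishart matrices with $d_k+p+1$ degrees of freedom. For $k\ge3$, take identity covariances and fixed means far from $0$ and from each other. Since
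\begin{equation}\label{sigma}
p^2(1/d_1+1/d_2)=(1+o(1))16I',
\end{equation}
Lemmas~\ref{lem:wishart} and~\ref{lem:overlap} show that this prior gives mass at least $1-e^{-cn}$ to $\Omega_I$. It remains to bound its Bayes risk.

With probability $1-o(1)$, the numbers of training points satisfy $N_k=(1+o(1))w_kn$. Condition on such numbers. Let $S_k$ be the sum of $Y_iY_i^\top$ over the training points of class $k$. By conjugacy, the posterior of $\Sigma_k$ is inverse Wishart with scale $d_k\Id+S_k$ and $d_k+N_k+p+1$ degrees of freedom. The predictive law $\bar P_k$ is the corresponding multivariate Student law. It is the mixture, over $\tau_k$, of the laws $\cN(0,X_k)$, where
$$
X_k=\tau_kM_k,\qquad M_k=\frac{d_k\Id+S_k}{d_k+N_k},\qquad\tau_k\sim\frac{d_k+N_k}{\chi^2_{d_k+N_k+2}} .
$$
We take $\tau_1,\tau_2$ independent of each other and of the data. By concavity of the minimum, the conditional Bayes risk is at least
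\begin{equation}\label{bayes}
w_1\E\int\min(\bar P_1,\bar P_2)\ge w_1\E\int\min\big(\cN(0,X_1),\cN(0,X_2)\big).
\end{equation}

Write $S_k-N_k\Id=(S_k-N_k\Sigma_k)+N_k(\Sigma_k-\Id)$. Given $\Sigma_k$, the first term is centered, and its expected squared Frobenius norm is $N_k[(\Tr\Sigma_k)^2+\Tr\Sigma_k^2]$. Lemma~\ref{lem:wishart}(i) therefore gives $\E M_k=\Id$ and
$$
\E\|M_k-\Id\|_F^2=(1+o(1))\frac{N_kp^2+N_k^2p^2/d_k}{(d_k+N_k)^2}=(1+o(1))\,\frac{p^2}{d_k}\cdot\frac{I'}{I'+v}.
$$
Also $\E\tau_k=1$ and $\mathrm{Var}(\tau_k)=O(1/n)$. The matrices $X_1,X_2$ are thus independent with mean $\Id$. Using \eqref{sigma},
$$
\E\|X_1-X_2\|_F^2=(1+o(1))\frac{16I'^2}{I'+v}+O(p/n)\le(1+o(1))\,16(1+\eps)^2R .
$$
Since $p=o(n)$, we have $\|X_k-\Id\|_{op}\to0$ in probability. By Markov's inequality, $\|X_1-X_2\|_F^2\le16(1+\eps)^3R$ with probability at least $\eps/2$ for large $n$. Lemma~\ref{lem:overlap} now shows that \eqref{bayes} is at least $c\exp(-(1+\eps)^4R)$. The terms $e^{-cn}$ are negligible, and $\eps$ is arbitrary. \qed

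\subsection{Proof of Theorem \ref{thm:threshold}}

The function $R(I)=I^2/(I+v_n)$ is increasing, and $\Psi_I$ is nonincreasing in $I$.

The condition in (i) is equivalent to $R(I)\to\infty$. If it holds, apply Theorem~\ref{thm:exponent} at the level $I'\le I$ with $R(I')=\min(R(I),\log n)$. Conversely, suppose that $\Psi_I\to0$ while $R(I)$ is bounded along a subsequence. Choose $I'$ with $R(I')=\min(\log n,\sqrt{\log(1/\Psi_I)})$. Eventually $I'\ge I$ along this subsequence. Then $\Psi_I\ge\Psi_{I'}\ge e^{-2R(I')}$, a contradiction.

For (ii), note that $R(\bar I_n)=\log n$. For $\lambda>0$, the value $R(\lambda\bar I_n)$ lies between $\lambda\log n$ and $\lambda^2\log n$. Apply Theorem~\ref{thm:exponent} with $\lambda=1\pm\eps$, and conclude by monotonicity. \qed

\section{Technical Lemmas}

\begin{lemma}\label{lem:stable}
For all $L,\beta>0$ there are $a_1,\xi>0$ and an integer $k\ge2$, depending only on $(L,\beta)$, with the following property. Let $\mu$ be a symmetric law on $\R^p$ with $\KL(\mu\|\gamma)\le L$, and let $X_1,\dots,X_k$ be i.i.d.\ from $\mu$. Suppose that for every unit $v\in\R^k$, the law of $\sum_jv_jX_j$ is within $\xi$ of $\mu$ in total variation. Then $\gamma(A)\ge\beta$ implies $\mu(A)\ge a_1$.
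\end{lemma}

\begin{proof}
In this proof $c,C$ depend only on $L$. Let $f=d\mu/d\gamma$. Then $\int f\log_+f\,d\gamma\le L+1$, so
\begin{equation}\label{tail}
\mu(f>M)\le(L+1)/\log M\qquad\text{for }M>1.
\end{equation}

\emph{A component with bounded density.} Let $\mu_1$ be $\mu$ conditioned on $\{f\le e^{2L+2}\}$, an event of probability at least $1/2$. Let $\mu_2=2\mu-\mu_1$. Both are symmetric probability measures. The density of $\mu_1$ with respect to $\gamma$ is at most $C$. That of $\mu_2$ is at most $2f$, so $\KL(\mu_2\|\gamma)\le2L+3$.

Let $\Gamma$ be the covariance of $\mu_1$. For a symmetric matrix $B$, the Cauchy--Schwarz inequality gives
$$
|\langle\Gamma-\Id,B\rangle|\le C\|x^\top Bx-\Tr B\|_2\le C\|B\|_F .
$$
Thus $\|\Gamma-\Id\|_F\le C$. Each one-dimensional marginal of $\mu_1$ has Lebesgue density at most $C$, so $\Gamma\succeq c\Id$. Consequently $\KL(\gamma\|\cN(0,\Gamma))\le C$.

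Draw each $X_j$ from $\mu_1$ or $\mu_2$ by a fair coin, and let $N$ be the number drawn from $\mu_1$. Condition on $N$ with $\lambda=N/k\in[1/3,2/3]$. Then
$$
S:=k^{-1/2}\sum_jX_j=\sqrt\lambda\,S_1+\sqrt{1-\lambda}\,S_2,
$$
where $S_1,S_2$ are independent normalized sums of samples from $\mu_1,\mu_2$. For $\rho\in(0,1)$, let $\nu_N$ be the law of
$$
\rho\big(\sqrt\lambda\,G_\Gamma+\sqrt{1-\lambda}\,S_2\big)+\sqrt{1-\rho^2}\,G,
$$
where $G_\Gamma\sim\cN(0,\Gamma)$, $G\sim\gamma$ and $S_2$ are independent.

\emph{The law $\nu_N$ charges $A$.} Let $\nu'$ be defined like $\nu_N$, with $\Id$ in place of $\Gamma$. By data processing, $\KL(\nu'\|\nu_N)\le C$. The law $\nu'$ is that of $\sigma S_2+\sqrt{1-\sigma^2}\,G$, with $\sigma^2=\rho^2(1-\lambda)\le2/3$.

Apply (F3) independently to the summands of $S_2$, which are centered. This couples $S_2$ with some $G'\sim\gamma$ so that $\E\|S_2-G'\|^2\le C$. Joint convexity of $\KL$ yields
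$$
\KL(\gamma\|\nu')\le\frac{\sigma^2\,\E\|S_2-G'\|^2}{2(1-\sigma^2)}\le C .
$$
Two applications of (F4) give
\begin{equation}\label{a0}
\nu_N(A)\ge a_0,
\end{equation}
where $a_0>0$ depends on $(L,\beta)$ but not on $\rho$ or $k$.

\emph{Lindeberg replacement.} In $\rho S+\sqrt{1-\rho^2}\,G$, replace the $N$ summands from $\mu_1$ by $\cN(0,\Gamma)$ vectors, one at a time. The final law is $\nu_N$. Each replacement costs at most $\TV(T_s\mu_1,T_s\cN(0,\Gamma))$ in total variation, where
$$
s^2=\frac{\rho^2/k}{\rho^2/k+1-\rho^2}\le\frac1{k(1-\rho^2)} .
$$
Choose $s_0=s_0(L)\in(0,1)$ so that $E=s_0^2(\Gamma-\Id)$ has $\|E\|_F\le1/2$. The density of $T_{s_0}\cN(0,\Gamma)=\cN(0,\Id+E)$ has squared $L^2(\gamma)$ norm $\det(\Id-E^2)^{-1/2}\le2$. Let $h$ be its difference with the density of $T_{s_0}\mu_1$. Then $\|h\|_2\le C$, and $h$ is orthogonal to all polynomials of degree at most two. Hence $\|T_{s/s_0}h\|_2\le Cs^3$ for $s\le s_0$.

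The total cost is thus at most $Ck^{-1/2}(1-\rho^2)^{-3/2}$ for large $k$. Also $\PP(k/3\le N\le2k/3)\to1$. Together with \eqref{a0} and the hypothesis on $\mu$, this shows that for $k\ge k_0(L,\beta,\rho)$,
\begin{equation}\label{smoothed}
(T_\rho\mu)(A)\ge\PP\big(\rho S+\sqrt{1-\rho^2}\,G\in A\big)-\xi\ge\tfrac34a_0-\xi .
\end{equation}

\emph{Removing the smoothing.} Let $\phi=\mathbf 1_A-T_\rho\mathbf 1_A$. Then $|\phi|\le1$ and $\int\phi\,d\mu=\mu(A)-(T_\rho\mu)(A)$. For a uniform angle $\vartheta$, define
$$
\bar\phi(x,y)=\E_\vartheta\,\phi(x\cos\vartheta+y\sin\vartheta).
$$
The hypothesis gives $|\int\phi\,d\mu-\int\bar\phi\,d\mu^{\otimes2}|\le2\xi$. Restrict both variables to $\{f\le M\}$, and use \eqref{tail} and the Cauchy--Schwarz inequality. This yields
$$
\Big|\int\phi\,d\mu\Big|\le2\xi+\frac{2(L+1)}{\log M}+M\|\bar\phi\|_2 .
$$
Under $\gamma^{\otimes2}$, the vectors at angles $\vartheta$ and $\vartheta'$ have correlation $\cos(\vartheta-\vartheta')$. The Hermite expansion of $\mathbf 1_A$ therefore gives
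$$
\|\bar\phi\|_2^2\le\sup_{d\ge0}\ (1-\rho^d)^2\,\E\cos^d\vartheta .
$$
Since $\E\cos^d\vartheta\to0$ as $d\to\infty$, this bound tends to $0$ as $\rho\to1$. It does not depend on $p$ or $A$.

Choose $M$, and then $\rho$, so that $|\int\phi\,d\mu|\le2\xi+a_0/8$. Then choose $k$ so that \eqref{smoothed} holds, and set $\xi=a_0/24$. We obtain $\mu(A)\ge a_0/2=:a_1$.
\end{proof}

Two nondegenerate Gaussian laws can be brought by an affine map to the form
\begin{equation}\label{canon}
P_1=\cN(0,\Id),\qquad P_2=\cN\big(\theta,\mathrm{diag}(\lambda_i)^{-1}\big).
\end{equation}
Put $\omega_i=1-s+s\lambda_i$. Direct integration shows that $\psi(s)=-\log\int P_1^{1-s}P_2^s$ satisfies
\begin{align}
\psi(s)&=\frac12\sum_i\Big[\log\omega_i-s\log\lambda_i+\frac{s(1-s)\lambda_i\theta_i^2}{\omega_i}\Big]\notag\\
&=\frac{s(1-s)}2\sum_i\Big[\int_1^{\lambda_i}\frac{(y-1)\,dy}{y(1-s+sy)}+\frac{\lambda_i\theta_i^2}{\omega_i}\Big].\label{psi}
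\end{align}

\begin{lemma}\label{lem:chernoff}
Let $P_1\ne P_2$, and let $s$ maximize $\psi$. For every $\kappa\in(0,1)$,
$$
(1-s)\,\psi(\kappa s)+s\,\psi(1-\kappa(1-s))\ge\kappa(2-\kappa)\,\psi(s).
$$
\end{lemma}

\begin{proof}
By \eqref{psi}, $\psi(x)=x(1-x)\int(1-x+xy)^{-1}\Pi(dy)$ for a finite positive measure $\Pi$ with compact support in $(0,\infty)$. In particular $0<s<1$. Write
$$
1-x+xy=(1-s+sy)(1+a(x-s)),\qquad a=\frac{y-1}{1-s+sy}.
$$
Then, for some probability law of $a$,
$$
\psi(x)=\psi(s)\,\frac{x(1-x)}{s(1-s)}\ \E\frac1{1+a(x-s)} .
$$
The condition $\psi'(s)=0$ reads $\E a=(1-2s)/(s(1-s))$. Jensen's inequality gives
$$
\psi(x)\ge\psi(s)\,\frac{x(1-x)}{s^2+(1-2s)x}.
$$
Put $u=1-\kappa$ and $d=us+\kappa(1-s)$. The left side of the claim, divided by $\kappa\psi(s)$, is at least
$$
\frac{(1-s)(1-s+us)}d+\frac{s(s+u(1-s))}{1-d}
=1+u\,\frac{s(1-s)+u(1-2s)^2}{s(1-s)+u(1-u)(1-2s)^2}.
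$$
This is at least $1+u=2-\kappa$.
\end{proof}

\begin{lemma}\label{lem:wishart}
Let $p=o(n)$ and let $d_1,d_2\ge cn$ be integers. Let $W_j=G_jG_j^\top$, where $G_1,G_2$ are independent standard Gaussian matrices of sizes $p\times(d_j+p+1)$. Set $E_j=d_jW_j^{-1}-\Id$ and $\sigma^2=p^2(1/d_1+1/d_2)$. Let $B$ be a deterministic symmetric matrix.
\begin{itemize}
\item[(i)] $\E E_j=0$, $\ \E\|E_j\|_F^2=(1+o(1))p(p+1)/d_j$, and $\E\langle E_j,B\rangle^2\le C\|B\|_F^2/n$.
\item[(ii)] For each fixed $\zeta>0$ there is $c'>0$ such that, for large $n$ and with probability at least $1-e^{-c'n}$,
$$
\|E_j\|_{op}\le\zeta,\qquad|\langle E_j,B\rangle|\le\zeta\|B\|_F,\qquad\big|\,\|E_1-E_2\|_F-\sigma\big|\le\zeta(\sigma+1).
$$
\end{itemize}
\end{lemma}

\begin{proof}
The inverse Wishart moment formulas \cite{rosen} give $\E E_j=0$ and
$$
\E\langle E_j,B\rangle^2=\frac{2(\Tr B)^2+2d_j\|B\|_F^2}{(d_j+1)(d_j-2)} .
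$$
Summing over an orthonormal basis of symmetric matrices completes (i).

For (ii), it suffices to prove the bounds with $C\zeta$ in place of $\zeta$, for small $\zeta$. Let $\mathcal A$ be the event that all singular values of both matrices $G_j/\sqrt{d_j}$ lie in $[1-\zeta,1+\zeta]$. The singular values of a $p\times\nu$ standard Gaussian matrix are within $\sqrt p+x$ of $\sqrt\nu$, except with probability $2e^{-x^2/2}$ \cite{ds}. Hence $\PP(\mathcal A^c)\le e^{-c'n}$. On $\mathcal A$ we have $\|E_j\|_{op}\le C\zeta$. Restricted to $\mathcal A$, both $W_j/d_j$ and $E_j$ are $C/\sqrt n$-Lipschitz functions of $G_j$ in Frobenius norm.

We use the following consequence of (F1). Suppose that $\Phi$ is $C/\sqrt n$-Lipschitz on $\mathcal A$ and that $\PP(\Phi\le x)$ is bounded away from zero. Then $\PP(\Phi>x+\zeta)\le e^{-c'n}$. By (i) and Chebyshev's inequality, this applies to $\Phi=\pm\langle E_j,B\rangle/\|B\|_F$ with $x=\zeta$.

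Next let $X=\|W_1/d_1-W_2/d_2\|_F^2$. A direct computation gives
$$
\E X=(1+o(1))\,p(p+1)(1/d_1+1/d_2),
$$
so $\sqrt{\E X}=\sigma+o(\sigma+1)$. Since $X$ is a nonnegative polynomial of degree four, (F2) gives $\E X^2\le C(\E X)^2$. By the Markov and Paley--Zygmund inequalities, each of the events $X\le(1+\zeta)\E X$ and $X\ge(1-\zeta)\E X$ has probability bounded away from zero. Taking $\Phi=\pm\sqrt X$ gives $|\sqrt X-\sigma|\le C\zeta(\sigma+1)$ with the required probability. Finally,
$$
E_1-E_2=(\Id+E_1)(W_2/d_2-W_1/d_1)(\Id+E_2),
$$
so $\|E_1-E_2\|_F=(1+O(\zeta))\sqrt X$ on $\mathcal A$.
\end{proof}

\begin{lemma}\label{lem:mgf}
Fix $\eps\in(0,1)$, and let $p=o(n)$ and $N_1,N_2\ge cn$. Let $f$ be the score \eqref{def:f} with $(k,l)=(1,2)$, and set
$$
f_0=\tfrac12\big[\Tr(\hat\Theta_1\Sigma_1)-\Tr(\hat\Theta_2\Sigma_2)+\log\det\Sigma_2-\log\det\Sigma_1\big].
$$
There is $c'>0$ such that the following holds for large $n$. For any nondegenerate $P_1,P_2$ and any fixed $s\in(0,1-\eps]$, with probability at least $1-e^{-c'n}$,
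$$
\log\int e^{s(f-f_0)}dP_1\le-(1-\eps)\psi(s)+(1+\eps)\frac{s^2p^2}4\Big(\frac1{N_1}+\frac1{N_2}\Big)+1 .
$$
\end{lemma}

\begin{proof}
By affine equivariance, we may assume \eqref{canon}. Write $\psi=\psi(s)$. In this proof $C$ depends only on $\eps$. Let $z_1(y)=y$ and $z_2(y)=\mathrm{diag}(\sqrt{\lambda_i})(y-\theta)$. Then
$$
f-f_0=\log(P_2/P_1)+\phi_1-\phi_2,
$$
where
$$
\phi_j=\tfrac12\big[(z_j-h_j)^\top(\Id+E_j)(z_j-h_j)-\|z_j\|^2-\Tr E_j\big].
$$
Here $h_j\sim\cN(0,\Id/N_j)$, and $E_1,E_2$ are as in Lemma~\ref{lem:wishart} with $d_j=N_j-p-2$. Hence
\begin{equation}\label{tilt}
\int e^{s(f-f_0)}dP_1=e^{-\psi}\int e^{s(\phi_1-\phi_2)}d\tilde P,\qquad\tilde P\propto P_1^{1-s}P_2^s .
\end{equation}
Under $\tilde P$ we can write $z_j=a_j+D_j\xi$ for $j=1,2$, with the same $\xi\sim\gamma$. The matrices $D_j$ are diagonal and positive, with
$$
(D_1)_{ii}^2=\frac1{\omega_i},\quad(a_1)_i=\frac{s\lambda_i\theta_i}{\omega_i},\qquad
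(D_2)_{ii}^2=\frac{\lambda_i}{\omega_i},\quad(a_2)_i=-\frac{(1-s)\sqrt{\lambda_i}\,\theta_i}{\omega_i}.
$$

We claim that, for $j=1,2$,
\begin{equation}\label{self}
s\|D_j\|_{op}^2\le C,\qquad s\|a_j\|^2+s\|D_j-\Id\|_F^2+s^2\|D_j^2-\Id\|_F^2\le C\psi .
\end{equation}
The first bound follows from $\omega_i\ge\max(\eps,s\lambda_i)$. For $y$ between $1$ and $\lambda_i$, we have $y(1-s+sy)\le(1+\lambda_i)\omega_i/\eps$. Thus \eqref{psi} implies
$$
s\sum_i\Big[\frac{(\lambda_i-1)^2}{(1+\lambda_i)\omega_i}+\frac{\lambda_i\theta_i^2}{\omega_i}\Big]\le C\psi .
$$
On the other hand, $(a_j)_i^2\le\lambda_i\theta_i^2/\omega_i$. For $D=(D_j)_{ii}$, the explicit formulas give
$$
(D-1)^2\le\frac{(D^2-1)^2}{1+D^2}\le\frac{(\lambda_i-1)^2}{(1+\lambda_i)\omega_i}.
$$
Finally, $s^2(D^2-1)^2\le Cs(D-1)^2$ by the first bound. This proves \eqref{self}.

Fix a small $\zeta>0$. With probability at least $1-e^{-c'n}$, we have $\|h_j\|\le\zeta$, and the bounds of Lemma~\ref{lem:wishart}(ii) hold with $B=D_j^2-\Id$ for $j=1,2$. We work on this event. Expanding in $\xi$ gives
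$$
s(\phi_1-\phi_2)=\tfrac12(\xi^\top F\xi-\Tr F)+s(b_1-b_2)^\top\xi+s(u_1-u_2),
$$
where
\begin{gather*}
F=s(D_1E_1D_1-D_2E_2D_2),\qquad b_j=D_j\big(E_ja_j-(\Id+E_j)h_j\big),\\
2u_j=\langle E_j,D_j^2-\Id\rangle+a_j^\top E_ja_j+h_j^\top(\Id+E_j)(h_j-2a_j).
\end{gather*}
By \eqref{self},
$$
\|F\|_{op}\le C\zeta,\qquad s\|b_j\|\le C\zeta(\sqrt\psi+1),\qquad s|u_j|\le C\zeta(\psi+1).
$$
Using $DED-E=(D-\Id)ED+E(D-\Id)$, we also get
$$
\|F\|_F\le s\|E_1-E_2\|_F+C\zeta\sqrt\psi\le(1+\zeta)s\sigma+C\zeta(\sqrt\psi+1).
$$
The inequality $(x+y)^2\le(1+\zeta)x^2+(1+1/\zeta)y^2$ then gives $\|F\|_F^2\le(1+C\zeta)s^2\sigma^2+C\zeta(\psi+1)$. For any vector $b$,
\begin{align*}
\log\E e^{(\xi^\top F\xi-\Tr F)/2+b^\top\xi}
&=-\tfrac12\log\det(\Id-F)-\tfrac12\Tr F+\tfrac12b^\top(\Id-F)^{-1}b\\
&\le\tfrac14(1+C\zeta)\|F\|_F^2+\|b\|^2 .
\end{align*}
So the logarithm of \eqref{tilt} is at most $-\psi+C\zeta(\psi+1)+(1+C\zeta)s^2\sigma^2/4$. Since $d_j/N_j\to1$, the claim follows by taking $\zeta$ small enough.
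\end{proof}

\begin{lemma}\label{lem:overlap}
Let $\varphi_j$ be the density of $\cN(0,X_j)$, where $\|X_j-\Id\|_{op}\le\zeta\le1/10$ for $j=1,2$. Let $D=\|X_1-X_2\|_F$. For an absolute constant $C$,
$$
\mathrm{Ch}(\varphi_1,\varphi_2)\ge(1-C\zeta)\frac{D^2}{16},\qquad
\int\min(\varphi_1,\varphi_2)\ge\exp\Big(-(1+C\zeta)\frac{D^2}{16}-D\Big).
$$
\end{lemma}

\begin{proof}
Let $\Theta=(X_1^{-1}+X_2^{-1})/2$ and $B=\Theta^{-1/2}(X_1^{-1}-X_2^{-1})\Theta^{-1/2}/2$. The eigenvalues $b_i$ of $B$ are $O(\zeta)$, and $\|B\|_F=(1+O(\zeta))D/2\le D$. Let $\bar\varphi$ be the density of $\cN(0,\Theta^{-1})$. Then
$$
\sqrt{\varphi_1\varphi_2}=e^{-\beta}\bar\varphi,\qquad\beta=-\tfrac14\sum_i\log(1-b_i^2)=(1+O(\zeta))\frac{D^2}{16}.
$$
This gives the first bound.

Under $\bar\varphi$, the variable $\ell=\log(\varphi_1/\varphi_2)$ is distributed as $\sum_i(\operatorname{artanh}b_i-b_i\xi_i^2)$ with $\xi\sim\gamma$. Hence $\E|\ell|\le C\zeta\|B\|_F^2+\sqrt2\|B\|_F$. By Jensen's inequality,
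$$
\int\min(\varphi_1,\varphi_2)=e^{-\beta}\,\E e^{-|\ell|/2}\ge e^{-\beta-\E|\ell|/2},
$$
which gives the second bound.
\end{proof}

\end{document}
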